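\documentclass[a4paper]{amsart}

\usepackage{amsmath, amssymb, amsfonts}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
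\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cork}{\operatorname{cork}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On Chow groups modulo $\ell$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective threefolds in characteristic $p$ whose Chow group of curves is infinite modulo every prime $\ell\neq p$. They exist over every algebraically closed field of characteristic $p$ other than $\overline{\F}_p$: one may take any smooth projective model of the hypersurface $\prod_{i=1}^4(x_i^p-x_i)=t$ with $t$ transcendental. The same construction works in the middle codimension in every higher odd dimension. The cycles are cut out by graphs of Frobenius and are detected by extensions of Kummer sheaves by a Kloosterman sheaf. It follows that these threefolds have infinite unramified cohomology and, for odd $p$, an infinite Witt group.
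\end{abstract}

\maketitle

\section{Introduction}

C.~Schoen discovered that the Chow groups of a smooth projective variety over an algebraically closed field may be infinite modulo a prime number. Later B.~Totaro found a threefold for which this happens at all primes at once.

\begin{theorem}[{\cite{Sch02}, \cite{To16}}] \label{thm:schoen_totaro}
If $C$ is the Fermat cubic curve over $\overline{\Q}$, then $\CH^2(C^3)/\ell$ is infinite for every prime $\ell\equiv 1 \pmod 3$. If $A$ is a very general principally polarized complex abelian threefold, then $\CH^2(A)/\ell$ is infinite for every prime $\ell$.
\end{theorem}
\noindent
Both examples live in characteristic zero. Here we prove that the phenomenon occurs in every positive characteristic as well.

Let $X$ be a smooth projective variety over an algebraically closed field in which $\ell$ is invertible. Algebraically trivial cycles form a divisible group, so $\CH^i(X)/\ell$ is finite for $i=0,1,\dim X$. Curves on threefolds are therefore the first case of interest. By the rigidity theorem \cite{Le86} the groups $\CH^i(X)/\ell$ do not change under extensions of algebraically closed fields, so one would like to have examples over as small a field as possible.

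Other infinite Chow groups modulo $\ell$ were found by A.~Rosenschon and V.~Srinivas \cite{RS10}, H.~Diaz \cite{Di21} and F.~Scavia \cite{Sca24}; the introduction of \cite{CTS26} gives a recent account. All of these examples are in characteristic zero, and all of them build on the work of S.~Bloch and H.~Esnault \cite{BE96}. That work has two ingredients. The first is a Galois-theoretic argument: a cycle with a nontrivial Abel--Jacobi invariant is not divisible, provided that the relevant part of the third cohomology with torsion coefficients survives at the generic point. The second is a proof of this survival, which uses a place of good ordinary reduction with residue characteristic $\ell$. A field of characteristic $p\neq \ell$ has no such places, and we are not aware of an earlier example over such a field. Our main result is the following.

\begin{theorem}[Theorem~\ref{thm:main}] \label{thm:main_intr}
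Let $\Omega$ be an algebraically closed field of characteristic $p>0$, let $t\in\Omega$ be transcendental over $\F_p$ and let $n\ge 2$. Consider the hypersurface
\[
Y=\bigl\{(x_1^p-x_1)(x_2^p-x_2)\cdots(x_{2n}^p-x_{2n})=t\bigr\}\subset \A^{2n}_\Omega.
\]
Let $X$ be a smooth variety of dimension $2n-1$ over $\Omega$ that admits a dominant rational map to $Y$. Then for every prime $\ell\neq p$ the group $\CH^n(X)\otimes\QZ$ is a direct sum of infinitely many copies of $\QZ$. In particular, $\CH^n(X)/\ell$ is infinite.
\end{theorem}
\noindent
The theorem applies to every smooth projective model of $Y$ and also to every nonempty open subset of $Y$. The case $n=2$ gives the following two statements.

\begin{corollary}[Corollary~\ref{cor:all_codim}]
Let $\Omega\neq\overline{\F}_p$ be an algebraically closed field of characteristic $p$ and let $e\ge 3$. There is a smooth projective variety $X$ of dimension $e$ over $\Omega$ such that $\CH^i(X)/\ell$ is infinite for all $2\le i\le e-1$ and all primes $\ell\neq p$.
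\end{corollary}

\begin{corollary}[Corollary~\ref{cor:witt}]
Over the same fields there is a smooth projective threefold $X$ such that $\coh^3_{\nr}(X,\Z/\ell)$ is infinite for all primes $\ell\neq p$. If $p$ is odd, then the Witt group of $X$ is not finitely generated.
\end{corollary}

We do not treat the prime $\ell=p$ or the ground field $\overline{\F}_p$. The latter is expected to be a true exception. Beilinson's conjecture that rational and numerical equivalence agree over $\overline{\F}_p$ after tensoring with $\Q$ would make $\CH^i(X)\otimes\QZ$ a finite sum of copies of $\QZ$ for every smooth projective $X$ over this field.

The cycles in Theorem~\ref{thm:main_intr} are explicit. For a power $q$ of $p$ they are given by the equations
\begin{equation} \label{eq:cycles}
x_{2j}=x_{2j-1}^q+b_j\quad (1\le j\le n),\qquad \prod_{j=1}^n(x_{2j-1}^p-x_{2j-1})=u,
\end{equation}
where $b_j\in\F_p$ and $u^{q+1}=t$. The use of Frobenius and of roots of order $q+1$ to produce many independent cycles is familiar from elliptic curves of large rank \cite{TS67,Ul14}.

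To detect these cycles we keep the first ingredient of Bloch--Esnault, recast as a statement about submodules of a Galois module. The middle cohomology of $Y$ contains an irreducible Kloosterman representation. Deleting the cycles \eqref{eq:cycles} enlarges it by $q+1$ Kummer characters, and none of the nontrivial ones splits off. Hence the restriction to the generic point is nearly injective on the whole extension as soon as it is nonzero on the Kloosterman part. In place of the second ingredient we compute an iterated residue on the total space of the family $t\mapsto Y$. This step is close in spirit to O.~Gabber's argument for products of elliptic curves in the appendix to \cite{CT02}.

Section~2 relates Chow groups to the cohomology of the function field. In Section~3 we construct the extension of Kummer sheaves by a Kloosterman sheaf and bound its subsheaves. Section~4 deals with the restriction to the generic point, and Section~5 contains the proofs of the results stated above. Two standard lemmas are placed in the Appendix. We use the basic theorems of \'etale cohomology freely; a convenient reference is \cite{De77}.

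\begin{notation}
The conventions below are in force throughout.
\begin{itemize}
\item
$p$ and $\ell$ are distinct primes, $k=\overline{\F}_p$, and $\Omega$ is an algebraically closed field containing $k$. Varieties are integral.
\item
$n\ge 2$ is an integer and $d=2n-1$.
\item
$\wp(x)=x^p-x$.
\item
Cohomology is \'etale cohomology. We fix a compatible system of $\ell$-power roots of unity in $k$ and omit Tate twists.
\item
Let $E$ be a finite extension of $\Q_\ell$ with ring of integers $\Oo$. A torsion $\Oo$-module $A$ is \textit{cofinitely generated} if $A[\ell]$ is finite. In this case $A$ is the sum of $(E/\Oo)^r$ and a finite module, and $r=\cork_\Oo A$ is the \textit{corank} of $A$. We drop the subscript when $\Oo=\Z_\ell$.
\item
Subquotients of cofinitely generated modules are cofinitely generated. On such modules the functor $V(A)=\Hom_\Oo(E,A)$ is exact, and $\dim_E V(A)=\cork_\Oo A$.
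\end{itemize}
\end{notation}

\section{Cycles and cohomology of the function field}

This section reduces the problem to finding many cohomology classes of the function field that extend outside a closed subset of codimension $n$.

\begin{definition}
Let $X$ be a smooth variety over $\Omega$ and let $Z\subset X$ be a closed subset of codimension at least $n$, possibly empty. Put
\[
I(X,Z)=\im\left[\coh^d(X-Z,\QZ)\to \coh^d(\Omega(X),\QZ)\right].
\]
This group is cofinitely generated, since $\coh^d(X-Z,\Z/\ell)$ is finite. It grows with $Z$, and we write $I(X)$ for the union over all $Z$.
\end{definition}

\begin{definition} \label{def:lambda}
Suppose in addition that $X$ is affine of dimension $d$. Let $\cZ^n(X)$ be the group of cycles of codimension $n$ and let $\cZ^n_Z(X)$ be the subgroup of those supported on $Z$. The cycle class identifies $\cZ^n_Z(X)\otimes\QZ$ with $\coh^{2n}_Z(X,\QZ)$, compatibly with enlarging $Z$ \cite[Cycle, \S2]{De77}. By Artin's vanishing theorem $\coh^{2n}(X,\QZ)=0$. Thus the sequence of cohomology with supports takes the form
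\[
\coh^d(X,\QZ)\to\coh^d(X-Z,\QZ)\xrightarrow{\partial}\cZ^n_Z(X)\otimes\QZ\to 0.
\]
Lifting along $\partial$ and restricting to the generic point gives a surjection from $\cZ^n_Z(X)\otimes\QZ$ to $I(X,Z)/I(X,\emptyset)$. In the colimit over $Z$ we get a surjection
\[
\lambda\colon \cZ^n(X)\otimes\QZ\to I(X)/I(X,\emptyset).
\]
\end{definition}

\begin{lemma} \label{lm:lambda}
The homomorphism $\lambda$ factors through $\CH^n(X)\otimes\QZ$.
\end{lemma}
\begin{proof}
Let $W\subset X$ be a subvariety of codimension $n-1$, let $f\in\Omega(W)^*$ and let $r\ge 1$. Choose a proper closed subset $Z\subset W$ such that $W-Z$ is smooth and $f$ is invertible on it. Let $\gamma$ be the image of the Kummer class of $f$ under the Gysin map
\[
\coh^1(W-Z,\Z/\ell^r)\to\coh^{2n-1}(X-Z,\Z/\ell^r).
\]
The boundary of $\gamma$ in $\coh^{2n}_Z(X,\Z/\ell^r)$ is, up to sign, the class of $\dv(f)$. This is the description of the last differential of the Bloch--Ogus complex, see \cite[\S7]{BO74}. On the other hand, $\gamma$ vanishes on $X-W$, which is nonempty because $n\ge 2$. Hence $\lambda(\dv(f)\otimes\ell^{-r})=0$.
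\end{proof}

\begin{remark}
For $n=2$ the map $\lambda$ is essentially inverse to the differential $\coh^3_{\nr}(X)\to\CH^2(X)\otimes\QZ$ of the Bloch--Ogus spectral sequence. For general $n$ constructions of this kind belong to S.~Schreieder's theory of refined unramified cohomology \cite{Schr23}.
\end{remark}

\begin{lemma} \label{lm:criterion}
Let $Y$ be a smooth variety of dimension $d$ over an algebraically closed subfield $\Omega_0\subset\Omega$, and suppose that the coranks of the groups $I(Y,Z)$ are unbounded. Let $X$ be a smooth variety of dimension $d$ over $\Omega$ with a dominant rational map to $Y_\Omega$. Then $\CH^n(X)\otimes\QZ$ is not cofinitely generated.
\end{lemma}
\begin{proof}
Choose a nonempty affine open subset $X_o\subset X$ on which the rational map is a flat morphism $g\colon X_o\to Y_\Omega$. If $Z\subset Y$ is closed of codimension at least $n$, then so is $Z'=g^{-1}(Z_\Omega)\subset X_o$, and pullback gives a homomorphism
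\[
I(Y,Z)\to I(X_o,Z').
\]
Its kernel is killed by $[\Omega(X):\Omega(Y)]$ by Lemma~\ref{lm:field_extension}. Being cofinitely generated, the kernel is finite. So the coranks of the groups $I(X_o,Z')$ are unbounded, and $I(X_o)/I(X_o,\emptyset)$ is not cofinitely generated. By Lemma~\ref{lm:lambda} this group is a quotient of $\CH^n(X_o)\otimes\QZ$, which in turn is a quotient of $\CH^n(X)\otimes\QZ$.
\end{proof}

\section{Extensions of Kummer sheaves by a Kloosterman sheaf}

We now work over $k$. We construct a lisse sheaf on $\Gm$ of large rank and show that it has almost no subsheaves avoiding the Kloosterman sheaf.

\begin{notation} \label{not:sheaves}
Fix a power $q$ of $p$ and a finite extension $E$ of $\Q_\ell$ containing the roots of unity of order $p(q+1)$. Let $\Oo$ be its ring of integers and let $\psi\colon\F_p\to\Oo^*$ be a nontrivial character.
\begin{itemize}
\item
$\cL_\psi$ is the Artin--Schreier sheaf on $\A^1$. It is a lisse $\Oo$-sheaf of rank one and a direct summand of $\wp_*\Oo$.
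\item
For a character $\chi\colon\mu_{q+1}(k)\to E^*$ we denote by $\cK_\chi$ the Kummer sheaf on $\Gm$. The $q+1$ sheaves $\cK_\chi$ are pairwise nonisomorphic, and their sum is $[q+1]_*E$.
\item
$T=\Gm^{2n}$ has coordinates $y_1,\dots,y_{2n}$, and $\pi\colon T\to\Gm$ is the product $y_1y_2\cdots y_{2n}$. The coordinate on the target is $t$.
\item
$\cL=\cL_\psi\boxtimes\cL_{\psi^{-1}}\boxtimes\dots\boxtimes\cL_\psi\boxtimes\cL_{\psi^{-1}}$ is the pullback of $\cL_\psi$ along the function $y_1-y_2+\dots+y_{2n-1}-y_{2n}$ on $T$.
\end{itemize}
Until the end of this section all sheaves are tensored with $E$.
\end{notation}

We need the following theorem of P.~Deligne.

\begin{theorem}[{\cite[Sommes trig., Th\'eor\`eme~7.8]{De77}, \cite[Theorem~4.1.1]{Ka88}}] \label{thm:deligne}
Let $\cL'$ be the pullback of $\cL_\psi$ along $y_1+\dots+y_{2n}$. Then $\R^i\pi_!\cL'=0$ for $i\neq d$, and the Kloosterman sheaf $\R^d\pi_!\cL'$ is lisse of rank $2n$ on $\Gm$. At infinity it has no nonzero invariants under wild inertia, and its Swan conductor equals $1$.
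\end{theorem}

\begin{lemma} \label{lm:V}
We have $\R^i\pi_*\cL=0$ for $i\neq d$, and $\cV=\R^d\pi_*\cL$ is an irreducible lisse sheaf of rank $2n$ on $\Gm$.
\end{lemma}
\begin{proof}
Every nonzero subquotient of the Kloosterman sheaf has a positive integral Swan conductor at infinity. The conductors add up to $1$, so the sheaf is irreducible. Changing the signs of $n$ of the coordinates turns $\cL'$ into $\cL^{-1}$ and multiplies $\pi$ by $(-1)^n$. Hence $\R\pi_!\cL^{-1}$ is an irreducible lisse sheaf of rank $2n$ placed in degree $d$. As $\pi$ is smooth of relative dimension $d$, Poincar\'e duality gives
\[
\R\pi_*\cL\cong \R\mathcal{H}om(\R\pi_!\cL^{-1},E)[-2d],
\]
and the lemma follows.
\end{proof}

\begin{definition} \label{def:S}
Let $S\subset T$ be the subtorus of codimension $n$ given by $y_{2j}=y_{2j-1}^q$ for $1\le j\le n$. It has coordinates $s_j=y_{2j-1}$. Put $U=T-S$ and write $\pi_S$ and $\pi_U$ for the restrictions of $\pi$. We set
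\[
\cW=\R^d\pi_{U*}(\cL|_U).
\]
The function $\sum_j(s_j-s_j^q)$ is of the form $\wp(g)$ with $g$ a polynomial, so $\cL|_S$ is constant. Moreover, $\pi_S=(s_1\cdots s_n)^{q+1}$.
\end{definition}

\begin{lemma} \label{lm:W}
We have $\R^i\pi_{U*}(\cL|_U)=0$ for $i<d$, and there is an exact sequence of lisse sheaves on $\Gm$
\[
0\to\cV\to\cW\to\bigoplus_\chi\cK_\chi\to 0,
\]
where $\chi$ runs over all characters of $\mu_{q+1}(k)$.
\end{lemma}
\begin{proof}
Purity for the smooth pair $(T,S)$ gives a triangle
\[
\R\pi_{S*}E[-2n]\to\R\pi_*\cL\to\R\pi_{U*}(\cL|_U)\to\R\pi_{S*}E[-d].
\]
The map $s_1\cdots s_n\colon S\to\Gm$ is isomorphic to the projection $\Gm^{n-1}\times\Gm\to\Gm$. Therefore $\pi_{S*}E=[q+1]_*E=\bigoplus_\chi\cK_\chi$. The vanishing and the exact sequence now follow from Lemma~\ref{lm:V}. The sheaf $\cW$ is lisse because it is an extension of lisse sheaves.
\end{proof}

\begin{lemma} \label{lm:gysin}
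Let $\chi\neq 1$ and put $\cM=\cL\otimes\pi^*\cK_\chi$. Then the Gysin map
\[
\coh^0(S,\cM)\to\coh^{2n}(T,\cM)
\]
is injective.
\end{lemma}
\begin{proof}
The sheaf $\cM|_S$ is constant of rank one by Definition~\ref{def:S}. By Poincar\'e duality it is enough to show that the restriction
\[
\coh^{2n}_c(T,\cM^{-1})\to\coh^{2n}_c(S,\cM^{-1})\cong E
\]
is nonzero. Put $\cA=\cL_{\psi^{-1}}\otimes\cK_{\chi^{-1}}$ and $\cB=\cL_\psi\otimes\cK_{\chi^{-1}}$, both on $\Gm$. Then $\cM^{-1}$ is the external product of $n$ copies of $\cA\boxtimes\cB$. The subtorus $S$ is the product of $n$ copies of the graph of the $k$-morphism $\phi\colon\Gm\to\Gm$, $s\mapsto s^q$. Since $\phi^*\cL_\psi\cong\cL_\psi$ and $\chi^{-q}=\chi$, we have $\phi^*\cB\cong\cA^{-1}$. By the K\"unneth formula it suffices to check that the pairing
\[
\coh^1_c(\Gm,\cA)\times\coh^1_c(\Gm,\cB)\to\coh^2_c(\Gm,E),\qquad (a,b)\mapsto a\cup\phi^*b,
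\]
is nonzero.

The morphism $\phi$ is a universal homeomorphism, so $\phi^*$ maps $\coh^1_c(\Gm,\cB)$ isomorphically onto $\coh^1_c(\Gm,\cA^{-1})$. The rank one sheaf $\cA^{-1}$ is ramified at $0$, because $\chi\neq 1$, and also at $\infty$. Hence $\coh^1_c(\Gm,\cA^{-1})\cong\coh^1(\Gm,\cA^{-1})$, and the pairing is perfect by Poincar\'e duality. Finally, $\cA$ is tame at $0$ and has Swan conductor $1$ at $\infty$. Thus $\coh^1_c(\Gm,\cA)$ has dimension one by the Grothendieck--Ogg--Shafarevich formula.
\end{proof}

\begin{theorem} \label{thm:subsheaves}
A lisse subsheaf $\cN\subset\cW$ that does not contain $\cV$ has rank at most one.
\end{theorem}
\begin{proof}
Since $\cV$ is irreducible, $\cN\cap\cV=0$. So $\cN$ embeds into $\bigoplus_\chi\cK_\chi$ and is a sum of distinct sheaves $\cK_\chi$. To see that only the trivial character can occur, we show that $\coh^0(\Gm,\cW\otimes\cK_\chi)=0$ for every $\chi\neq 1$.

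Let $\cM=\cL\otimes\pi^*\cK_\chi$. The vanishing statements of Lemmas~\ref{lm:V} and~\ref{lm:W}, the projection formula and the Leray spectral sequence give
\[
\coh^0(\Gm,\cV\otimes\cK_\chi)\cong\coh^d(T,\cM),\qquad \coh^0(\Gm,\cW\otimes\cK_\chi)\cong\coh^d(U,\cM).
\]
The first group vanishes, as $\cV$ is irreducible of rank greater than one. In the exact sequence
\[
\coh^d(T,\cM)\to\coh^d(U,\cM)\to\coh^0(S,\cM)\to\coh^{2n}(T,\cM)
\]
the last map is injective by Lemma~\ref{lm:gysin}. Hence $\coh^d(U,\cM)=0$.
\end{proof}

\section{Restriction to the generic point}

In this section we pass to torsion coefficients and prove that most of $\cW$ survives at the generic point of the geometric generic fibre of $\pi$.

\begin{notation} \label{not:generic}
We keep Notation~\ref{not:sheaves}, with $\cL$ regarded as an $\Oo$-sheaf again. Put $D=E/\Oo$ and $\cL_D=\cL\otimes_\Oo D$. Let $F=k(t)$, let $\overline{F}$ be an algebraic closure of $F$ and let $G=\Aut(\overline{F}/F)$ be the absolute Galois group. Denote by $T_F$ the generic fibre of $\pi$. Denote by $\overline{T}$, $\overline{S}$ and $\overline{U}$ the fibres of $\pi$, $\pi_S$ and $\pi_U$ over $\overline{F}$. The variety $\overline{T}$ is a torus of dimension $d$. Write $K=k(T)$ and $K'=\overline{F}(\overline{T})$.

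Put $H=\coh^d(\overline{T},\cL_D)$ and $M=\coh^d(\overline{U},\cL_D)$. These are cofinitely generated $\Oo$-modules with an action of $G$. Since $\overline{S}$ has codimension $n$, the module $H$ embeds into $M$. We consider the $G$-equivariant restriction map
\[
\rho\colon M\to\coh^d(K',\cL_D).
\]
\end{notation}

\begin{lemma} \label{lm:total_space}
The restriction $\coh^{2n}(T,\cL_D)\to\coh^{2n}(K,\cL_D)$ is nonzero.
\end{lemma}
\begin{proof}
Put $\Lambda=\Oo/\ell$ and identify it with $D[\ell]$. The covering $\wp\colon\A^1\to\A^1$ induces an isomorphism on cohomology with coefficients in $\Lambda$. Therefore all cohomology groups of $\cL_\psi\otimes\Lambda$ on $\A^1$ vanish, and the residue at the origin
\[
\coh^1(\Gm,\cL_\psi\otimes\Lambda)\to\coh^2_{\{0\}}(\A^1,\cL_\psi\otimes\Lambda)
\]
is an isomorphism. Choose a trivialization of $\cL_\psi$ over $k[[y]]$. The residue factors through $\coh^1(k((y)),\Lambda)$, which is free of rank one on the Kummer class $(y)$ and on which the residue is bijective. So there is a class in $\coh^1(\Gm,\cL_\psi\otimes\Lambda)$ that restricts to $(y)$. The same holds for $\psi^{-1}$.

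Let $\alpha\in\coh^{2n}(T,\cL\otimes\Lambda)$ be the external product of $2n$ such classes. The field $L=k((y_1))((y_2))\cdots((y_{2n}))$ contains $K$ and all the fields $k((y_i))$. Over $L$ the sheaf $\cL$ is trivialized and $\alpha$ becomes $(y_1)\cup\dots\cup(y_{2n})$. The iterated residue $\coh^{2n}(L,A)\to A$ is natural in the $\ell$-primary torsion group $A$, and it sends this cup product to $\pm1\in\Lambda\subset D$. Hence the image of $\alpha$ in $\coh^{2n}(L,\cL_D)$ is nonzero, and so is its image in $\coh^{2n}(K,\cL_D)$.
\end{proof}

\begin{lemma} \label{lm:rho_nonzero}
The homomorphism $\rho$ does not vanish on $H$.
\end{lemma}
\begin{proof}
The field $F$ has cohomological dimension one, and $\coh^{2n}(\overline{T},\cL_D)=0$ because $\overline{T}$ is affine of dimension $2n-1$. By the Hochschild--Serre spectral sequence the edge map
\[
\coh^1(G,H)\to\coh^{2n}(T_F,\cL_D)
\]
is therefore surjective. The spectral sequence is functorial for $\Spec K\to T_F$. So the composition of the edge map with the restriction to $K$ is equal to
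\[
\coh^1(G,H)\xrightarrow{\rho_*}\coh^1\bigl(G,\coh^d(K',\cL_D)\bigr)\to\coh^{2n}(K,\cL_D).
\]
If $\rho$ vanished on $H$, then $\coh^{2n}(T_F,\cL_D)\to\coh^{2n}(K,\cL_D)$ would be zero. This contradicts Lemma~\ref{lm:total_space}, since $\Spec K\to T$ factors through $T_F$.
\end{proof}

\begin{theorem} \label{thm:corank}
We have $\cork_\Oo\bigl(\rho(M)/\rho(H)\bigr)\ge q$.
\end{theorem}
\begin{proof}
The stalk of a higher direct image at the geometric generic point is the cohomology of the geometric generic fibre. Thus the representations of $G$
\[
V(H)=\coh^d(\overline{T},\cL\otimes E)\subset\coh^d(\overline{U},\cL\otimes E)=V(M)
\]
are the stalks of the lisse sheaves $\cV\subset\cW$. By Lemma~\ref{lm:W} we have $\cork_\Oo M/H=q+1$.

Let $N=\ker\rho$. The subspace $V(N)\subset V(M)$ is stable under $G$, and $G$ surjects onto the fundamental group of $\Gm$. So $V(N)$ is the stalk of a lisse subsheaf $\cN\subset\cW$.

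Suppose that $\cN$ contains $\cV$. Then $V(N\cap H)=V(H)$, so $H/(N\cap H)$ is finite. But $H$ is divisible, because $\coh^{d+1}(\overline{T},\cL/\ell)=0$. Hence $H\subset N$, contrary to Lemma~\ref{lm:rho_nonzero}.

Theorem~\ref{thm:subsheaves} now gives $\cork_\Oo N\le 1$. It follows that $\rho(M)/\rho(H)\cong M/(H+N)$ has corank at least $q$.
\end{proof}

\section{Chow groups of the hypersurface}

It remains to transfer Theorem~\ref{thm:corank} to the Artin--Schreier covering of $\overline{T}$ and to apply the results of Section~2.

\begin{definition} \label{def:Y}
Let $Y\subset\A^{2n}_{\overline{F}}$ be the hypersurface $\prod_{i=1}^{2n}\wp(x_i)=t$. The formulas $y_i=\wp(x_i)$ define a finite \'etale morphism $f\colon Y\to\overline{T}$, which is a torsor under $\F_p^{2n}$. In particular, $Y$ is smooth and affine of dimension $d$. It is irreducible: it is the Artin--Schreier covering $\wp(x_1)=t/\prod_{i\ge2}\wp(x_i)$ of an open subset of $\A^{2n-1}$, and the right-hand side has a simple pole along $x_2=0$.

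For a power $q$ of $p$ put $Z_q=f^{-1}(\overline{S})$, with $S$ as in Definition~\ref{def:S}. This closed subset has codimension $n$ and is the union of the subsets \eqref{eq:cycles}.
\end{definition}

\begin{lemma} \label{lm:corank_Y}
We have $\cork\bigl(I(Y,Z_q)/I(Y,\emptyset)\bigr)\ge q$.
\end{lemma}
\begin{proof}
The sheaf $\cL_D$ on $\overline{T}$ is a direct summand of $f_*D$. Hence the sequence $H\to M\xrightarrow{\rho}\coh^d(K',\cL_D)$ is a direct summand of the sequence
\[
\coh^d(Y,D)\to\coh^d(Y-Z_q,D)\to\coh^d(\overline{F}(Y),D).
\]
The latter is obtained from the analogous sequence with coefficients $\QZ$ by tensoring with the free $\Z_\ell$-module $\Oo$. So $\rho(M)/\rho(H)$ is a direct summand of
\[
\bigl(I(Y,Z_q)/I(Y,\emptyset)\bigr)\otimes_{\Z_\ell}\Oo.
\]
Tensoring with $\Oo$ preserves the corank, and we conclude by Theorem~\ref{thm:corank}.
\end{proof}

\begin{theorem} \label{thm:main}
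Let $t\in\Omega$ be transcendental over $\F_p$, and let $X$ be a smooth variety of dimension $2n-1$ over $\Omega$ with a dominant rational map to the hypersurface $\prod_{i=1}^{2n}\wp(x_i)=t$. Then for every prime $\ell\neq p$ the group $\CH^n(X)\otimes\QZ$ is a direct sum of infinitely many copies of $\QZ$, and $\CH^n(X)/\ell$ is infinite.
\end{theorem}
\begin{proof}
Take for $\overline{F}$ the algebraic closure of $k(t)$ in $\Omega$. The hypersurface is then $Y_\Omega$, with $Y$ as in Definition~\ref{def:Y}. Since $q$ is an arbitrary power of $p$, Lemma~\ref{lm:corank_Y} shows that the coranks of the groups $I(Y,Z)$ are unbounded. By Lemma~\ref{lm:criterion} the group $\CH^n(X)\otimes\QZ$ is not cofinitely generated. Both assertions follow from Lemma~\ref{lm:tensor}.
\end{proof}

\begin{remark}
Combining Lemmas~\ref{lm:lambda} and~\ref{lm:corank_Y} gives a more precise statement on $Y$ itself. For each $q$ the image of $\cZ^n_{Z_q}(Y)\otimes\QZ$ in $\CH^n(Y)\otimes\QZ$ has corank at least $q$.
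\end{remark}

\begin{corollary} \label{cor:all_codim}
Suppose that $\Omega\neq\overline{\F}_p$ and let $e\ge3$. There is a smooth projective variety $X$ of dimension $e$ over $\Omega$ such that $\CH^i(X)/\ell$ is infinite for all $2\le i\le e-1$ and all primes $\ell\neq p$.
\end{corollary}
\begin{proof}
Choose $t\in\Omega$ transcendental over $\F_p$ and take $n=2$. By de~Jong's theorem on alterations \cite[Theorem~4.1]{dJ96} there is a smooth projective threefold $X_0$ with a dominant rational map to $Y_\Omega$. Theorem~\ref{thm:main} shows that $\CH^2(X_0)/\ell$ is infinite for all $\ell\neq p$. By the projective bundle formula $\CH^2(X_0)$ is a direct summand of $\CH^i(X_0\times\PP^{e-3})$ for $2\le i\le e-1$.
\end{proof}

The deduction of the statement on Witt groups below follows R.~Parimala \cite{Pa88}.

\begin{corollary} \label{cor:witt}
Let $X$ be a smooth threefold as in Theorem~\ref{thm:main} with $n=2$. Then $\coh^3_{\nr}(X,\Z/\ell)$ is infinite for every prime $\ell\neq p$. If $p\neq2$, then the Witt group $W(X)$ is not finitely generated.
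\end{corollary}
\begin{proof}
The Bloch--Ogus spectral sequence \cite{BO74} gives an exact sequence
\[
\coh^3_{\nr}(X,\Z/\ell)\to\CH^2(X)/\ell\to\coh^4(X,\Z/\ell).
\]
The last group is finite, which proves the first assertion.

Let $p\neq 2$, and write $J(L)$ for the fundamental ideal in the Witt ring of a field $L$. By the Tsen--Lang theorem $J^4(\Omega(X))=0$, and $J^3(\Omega(x))=0$ for every point $x\in X$ of codimension one. Milnor's conjecture on quadratic forms \cite{OVV07} therefore gives isomorphisms
\[
J^3(\Omega(X))\cong\coh^3(\Omega(X),\Z/2),\qquad J^2(\Omega(x))\cong\coh^2(\Omega(x),\Z/2),
\]
which are compatible with residues. Thus $\coh^3_{\nr}(X,\Z/2)$ embeds into the subgroup of $W(\Omega(X))$ on which the second residues at all such points $x$ vanish. For a regular scheme of dimension at most three this subgroup is $W(X)$ \cite[\S10]{BW02}. So $W(X)$ contains an infinite group of exponent two and cannot be finitely generated.
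\end{proof}

\appendix

\section{Two lemmas about torsion coefficients}

For completeness we prove the two standard facts used above.

\begin{lemma} \label{lm:tensor}
Let $B$ be an abelian group such that $B\otimes\QZ$ is not cofinitely generated. Then $B\otimes\QZ$ is a direct sum of infinitely many copies of $\QZ$, and $B/\ell$ is infinite.
\end{lemma}
\begin{proof}
The group $B\otimes\QZ$ is divisible and $\ell$-primary torsion, so it is a direct sum of copies of $\QZ$. The number of copies is infinite by assumption. Tensoring the exact sequence
\[
0\to\Z/\ell\to\QZ\xrightarrow{\ell}\QZ\to0
\]
with $B$ shows that $B/\ell$ surjects onto the infinite group $(B\otimes\QZ)[\ell]$.
\end{proof}

\begin{lemma} \label{lm:field_extension}
Let $Y$ be a variety over an algebraically closed subfield $\Omega_0\subset\Omega$ and let $L$ be an extension of $\Omega(Y)$ of finite degree $e$. Then the kernel of
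\[
\coh^i(\Omega_0(Y),\QZ)\to\coh^i(L,\QZ)
\]
is killed by $e$.
\end{lemma}
\begin{proof}
Purely inseparable extensions do not change \'etale cohomology, and for separable extensions we have the corestriction. So the kernel of the restriction from $\Omega(Y)$ to $L$ is killed by $e$.

It remains to see that the restriction from $\Omega_0(Y)$ to $\Omega(Y)$ is injective. Represent an element of its kernel by a class $\alpha$ on a nonempty open subset $Y'\subset Y$. Cohomology commutes with filtered limits of affine schemes. Hence there are a finitely generated $\Omega_0$-subalgebra $A\subset\Omega$ and a nonempty open subset $W\subset Y'\times\Spec A$ on which the pullback of $\alpha$ vanishes. Choose a closed point $a\in\Spec A$ such that $W$ meets $Y'\times\{a\}$. Then $\alpha$ vanishes on the nonempty open subset $W\cap(Y'\times\{a\})$ of $Y'$.
\end{proof}

\begin{thebibliography}{OVV07}

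\bibitem[BW02]{BW02}
P.~Balmer and C.~Walter, \emph{A Gersten--Witt spectral sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 127--152.

\bibitem[BE96]{BE96}
S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem[BO74]{BO74}
S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 181--201.

\bibitem[CT02]{CT02}
J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O.~Gabber, Enseign. Math. (2) \textbf{48} (2002), 127--146.

\bibitem[CTS26]{CTS26}
J.-L.~Colliot-Th\'el\`ene and S.~Schreieder, \emph{Divisibility phenomena in motivic Bloch--Ogus theory}, arXiv:2605.22494.

\bibitem[De77]{De77}
P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. \textbf{569}, Springer, 1977.

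\bibitem[Di21]{Di21}
H.~A.~Diaz, \emph{Nondivisible cycles on products of very general abelian varieties}, J. Algebraic Geom. \textbf{30} (2021), 407--432.

\bibitem[dJ96]{dJ96}
A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Ka88]{Ka88}
N.~M.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies \textbf{116}, Princeton Univ. Press, 1988.

\bibitem[Le86]{Le86}
F.~Lecomte, \emph{Rigidit\'e des groupes de Chow}, Duke Math. J. \textbf{53} (1986), 405--426.

\bibitem[OVV07]{OVV07}
D.~Orlov, A.~Vishik and V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. (2) \textbf{165} (2007), 1--13.

\bibitem[Pa88]{Pa88}
R.~Parimala, \emph{Witt groups of affine three-folds}, Duke Math. J. \textbf{57} (1988), 947--954.

\bibitem[RS10]{RS10}
A.~Rosenschon and V.~Srinivas, \emph{The Griffiths group of the generic abelian 3-fold}, in: Cycles, motives and Shimura varieties, Tata Inst. Fund. Res., 2010, 449--467.

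\bibitem[Sca24]{Sca24}
F.~Scavia, \emph{Varieties over $\overline{\Q}$ with infinite Chow groups modulo almost all primes}, J. London Math. Soc. (2) \textbf{110} (2024).

\bibitem[Sch02]{Sch02}
C.~Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J. Algebraic Geom. \textbf{11} (2002), 41--100.

\bibitem[Schr23]{Schr23}
S.~Schreieder, \emph{Refined unramified cohomology of schemes}, Compos. Math. \textbf{159} (2023), 1466--1530.

\bibitem[TS67]{TS67}
J.~Tate and I.~R.~Shafarevich, \emph{The rank of elliptic curves}, Dokl. Akad. Nauk SSSR \textbf{175} (1967), 770--773.

\bibitem[To16]{To16}
B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. (2) \textbf{183} (2016), 363--375.

\bibitem[Ul14]{Ul14}
D.~Ulmer, \emph{Explicit points on the Legendre curve}, J. Number Theory \textbf{136} (2014), 165--194.

\end{thebibliography}

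\end{document}
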